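# Hilbert's sixteenth problem for plane curves, up to a constant factor in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an absolute constant factor, the least degree of a real plane curve with any prescribed arrangement of ovals. It is $\max_h h\sqrt{n_h}$, where $n_h$ is the largest number of nests of depth $h$ lying outside one another. We also show that any $N$ points in general position lie on a connected real curve of degree $O(\sqrt N)$.

## 1. Introduction

An *oval* is a two-sided embedded circle in $\mathbb RP^2$. An *arrangement* is a finite nonempty set of disjoint ovals, up to isotopy. A nonsingular real curve *realizes* an arrangement $S$ if its ovals form exactly $S$. (In odd degree there is also a one-sided component.) The first part of Hilbert's sixteenth problem asks which arrangements are realized in degree $m$. The answer is known only for $m\le7$; see [V, DK].

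A *nest of depth $h$* is a set of $h$ ovals totally ordered by inclusion. The *height* of an oval is the largest depth of a nest in which it is outermost, so empty ovals have height 1. Let $n_h$ be the number of ovals of height exactly $h$. Equivalently, $n_h$ is the largest number of nests of depth $h$ lying outside one another. Put
$$\omega(S)=\max_{h\ge1}\,h\sqrt{n_h}.$$

**Theorem 1.** *Let $S$ be any arrangement.*

*(a) If $S$ is realized in degree $m$, then $m\ge\omega(S)/\sqrt3$.*

*(b) $S$ is realized in every degree $m\ge1100\,\omega(S)$.*

Let $c(q)$ be the largest $N$ such that any $N$ points of $\mathbb RP^2$ in general position lie on a curve of degree $q$ with connected real locus. Estimating $c(q)$ is a classical problem, because it governs the restrictions obtainable from Bézout's theorem [V], [DK, §4]. Trivially $c(q)\le q(q+3)/2$.

**Theorem 2.** *(a) Any $N$ points of $\mathbb RP^2$ lie on one connected component of the real locus of a curve of degree at most $2\sqrt{3N}$.*

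*(b) $c(q)\ge\lfloor q^2/192\rfloor$. Hence $c(q)$ has order $q^2$.*

### Previous results

Suppose $S$ has $l$ ovals and its deepest nest has depth $H$. The inequalities of Harnack, Petrovskii and Arnold, and the known consequences of Bézout's theorem, give lower bounds on the degree of order $\max(\sqrt l,H)$. I know of no stronger order in the literature; the asymptotic strength of these restrictions is studied in [OK, KO]. In the other direction, a product of circles gives degree $2l$, a bound extended to nodal curves by Santos [S]. Patchworking [V] and iterated doubling [O] do much better for particular families.

Theorem 1 closes this gap for every arrangement. For example, $N$ nests of depth $N$ need degree of order $N^{3/2}$, whereas the restrictions above give only order $N$. It also has the following consequences.

* A curve of degree $m$ has at most $3m^2/h^2$ mutually exterior nests of depth $h$. The Harnack and Arnold inequalities give only $O(m^2/h)$. The constant 3 cannot be lowered below $1/2$, as one sees from $h$ nearby level curves of a Harnack curve.
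* Any nonempty subset of the ovals of a curve of degree $m$ is realized in degree $2100m$, since deleting ovals does not increase $\omega$.
* Every arrangement is realized in degree $\lceil1100\sqrt{lH}\,\rceil$, since $hn_h\le l$.

The general lower bounds I know for $c(q)$ are linear in $q$. For the one-component problem of Theorem 2(a), Welschinger invariants give a real rational curve of degree $q$ through $3q-1$ generic points [IKS]. Orevkov and Kharlamov [OK, §1.4] proposed a criterion according to which the maximum for connected curves would be $3q-1$. The value $c(4)=13$ recorded in [V] already exceeds this slightly. Theorem 2 shows that it fails by an unbounded factor.

Our constants are not optimized, and we do not obtain the exact classification in any new degree.

### Method

Fiedler-Le Touzé [F] excludes curves of degree nine with three nests by moving auxiliary curves in families. She tracks alternation along chains of ovals and finds a member of the family that crosses the nests too often for Bézout's theorem. Her auxiliary curves are rational, so they cannot escape a nest by leaving a small oval inside it.

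Like her, we apply Bézout's theorem to auxiliary curves, but ours have large genus, where that escape is the main difficulty. Our family is the complete linear system, and we track the alternation of signs along nested loops. The Borsuk–Ulam theorem selects the required member, as in the polynomial ham sandwich arguments of Stone–Tukey, Gromov and Guth.

The construction develops Wiman's doubling of a curve, iterated in [O], together with Brusotti's independent smoothing of nodes.

Throughout, $Z(G)\subset\mathbb RP^2$ is the real zero set of a form $G$, and $\rho=x^2+y^2+z^2$. Apart from textbook results, we use one consequence of Arnold's inequalities (see [A, DK, KO]):

**(A)** *A nonsingular real plane curve of degree $2k$ has at most $(k-1)(k-2)+1$ nonempty ovals.*

## 2. A curve that meets every loop

Fix a set $P\subset\mathbb RP^2$ of $N\ge1$ points. A *loop* is a smooth oval, disjoint from $P$, whose disc contains at least one point of $P$. Its *content* is the set of points of $P$ in that disc.

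**Proposition 3.** *Let $k=\lfloor\sqrt{3N}\rfloor$. Some nonzero real form of degree $2k$ has a zero on every loop.*

*Proof.* Let $G$ be a nonzero form of degree $2k$. Its sign at a point of $\mathbb RP^2$ is well defined. A *$G$-loop* is a loop on which $G$ does not vanish, so it has a sign. Disjoint loops with the same content are nested. A *$G$-system* is a finite set of disjoint $G$-loops in which, for each content, the loops with that content have alternating signs in their nesting order. Let $r(G)$ be the largest size of a $G$-system.

**Step 1: $r(G)\le M:=3N+k^2-3k+2$.**

Fix a $G$-system. Perturb $G$ to be nonsingular without changing its signs on these loops. The contents that occur are nonempty subsets of $P$, any two of which are disjoint or comparable. So there are at most $2N-1$ of them.

Two consecutive loops with the same content have opposite signs. Hence they are separated by an oval of $Z(G)$ with that content. Different pairs give different ovals. Each of these ovals surrounds a point of $P$, so at most $N$ of them are empty. By (A), the system has at most
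$$(2N-1)+N+(k^2-3k+3)=M$$
loops.

**Step 2: signs.** Let $\Sigma$ be a $G$-system of size $r(G)$, and let $p\in P$. Define $\epsilon_p$ as the sign of the innermost loop of $\Sigma$ around $p$, and as $0$ if there is none. We claim that $\epsilon_p$ does not depend on $\Sigma$.

Suppose that two maximum systems disagree at $p$. Loops of opposite signs around $p$ are disjoint, hence nested. So for one of the two systems, call it $\Sigma$, there is a $G$-loop $\gamma$ around $p$ such that either

* no loop of $\Sigma$ surrounds $p$, or
* $\gamma$ lies inside the innermost loop $\sigma\in\Sigma$ around $p$, and has the opposite sign.

Make $\gamma$ transverse to $\Sigma$. The loops of $\Sigma$ that meet $\gamma$ have the same sign as $\gamma$. They cut its disc along disjoint arcs into smaller discs. Take the one containing $p$ and push its boundary slightly inward. This gives a $G$-loop $\gamma'$ around $p$, inside $\gamma$, disjoint from $\Sigma$, and of the same sign as $\gamma$.

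If some loops of $\Sigma$ have the same content as $\gamma'$, they all surround $\gamma'$, and the innermost of them is $\sigma$. Thus $\Sigma\cup\{\gamma'\}$ is a larger $G$-system. This contradiction proves the claim, and we may write $\epsilon_p(G)$.

**Step 3: Borsuk–Ulam.** Suppose the proposition is false, so that $r(G)\ge1$ for all $G\ne0$. Order $P$, and let $\epsilon(G)$ be the first nonzero $\epsilon_p(G)$. Then $r(-G)=r(G)$ and $\epsilon(-G)=-\epsilon(G)$.

A $G$-system is also a $G'$-system, with the same signs, for all $G'$ near $G$. If moreover $r(G')=r(G)$, Step 2 gives $\epsilon(G')=\epsilon(G)$. So $\epsilon$ is locally constant on each level set of $r$.

On the unit sphere in the space of forms, put $A_i^\pm=\{r=i,\ \epsilon=\pm1\}$ and
$$f_i(G)=\operatorname{dist}(G,A_i^-)-\operatorname{dist}(G,A_i^+),\qquad 1\le i\le M,$$
with $f_i=0$ if these sets are empty. The map $(f_1,\dots,f_M)$ is continuous and odd. It has no zero, because $f_{r(G)}(G)\ne0$. By the Borsuk–Ulam theorem, $M$ is at least the dimension $2k^2+3k+1$ of the space of forms. But $3N\le k^2+2k$, so $M\le2k^2-k+2$, a contradiction. ∎

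*Proof of Theorem 1(a).* Let a curve of degree $m$ have $N=n_h\ge1$ mutually exterior nests of depth $h$. Choose a point off the curve inside the innermost oval of each nest, and take $G$ from Proposition 3.

Perturb the given curve so that it is transverse to the reduced curve underlying $G$. Each of the $hN$ ovals is a loop, so it meets $Z(G)$. Being two-sided, it does so an even number of times. Bézout's theorem gives $2hN\le2m\sqrt{3N}$, that is, $h\sqrt N\le\sqrt3\,m$. ∎

*Proof of Theorem 2(a).* Take $G$ from Proposition 3. Small circles show that $P\subset Z(G)$. Let $K$ be a component of $Z(G)$ containing some $p\in P$, and let $U$ be a small closed regular neighbourhood of $K$.

The boundary circles of $U$ are ovals on which $G$ does not vanish, so none surrounds $p$. Hence $U$ is the complement of disjoint discs, and it contains a one-sided circle. Any two one-sided circles intersect. Therefore only one component of $Z(G)$ meets $P$. ∎

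## 3. Removing the other components

This section proves Theorem 2(b). It is not needed for Theorem 1.

Let $q\ge8\sqrt{3N}$. The configurations of $N$ points lying on a curve of degree $q$ with connected real locus form a semialgebraic set. It suffices to show that this set is dense.

Given $P$, the last proof provides a reduced real form $G$ of degree $e\le2\sqrt{3N}$ and a component $K\supset P$ of $Z(G)$ which is not a point. We construct a curve of degree $4e$ whose real locus is one oval passing arbitrarily close to every point of $P$. Adding $q-4e$ lines that meet this oval then finishes the proof.

Let $C$ be the complex curve $G=0$, with irreducible components $C_i$ of degrees $e_i$. View $K$ as a graph whose vertices are the singular points of $C$ on $K$, or one arbitrary point if there are none. At most $ee_i$ edges lie on $C_i$. Indeed, each real branch at a vertex accounts for two edge ends, and each branch at a singular point contributes to the $(e-1)e_i$ intersections of $C_i$ with a generic polar of $C$.

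Delete a short open arc, avoiding $P$, from each edge outside a spanning tree. This leaves a tree $K_0\supset P$. Let $t_i\le ee_i$ be the number of arcs deleted from $C_i$.

By $C^1$ polynomial approximation, after moving the cut points slightly, there is a real form $f$ of some degree $2n$ with the following properties. On $Z(G)$ it has simple zeros at the cut points, is positive on the rest of $K_0$, and is negative elsewhere. We may assume that $f=0$ meets $C$ transversally at smooth points. We now reduce the degree of $f$.

Write the non-real zeros of $f$ on $C$ as $E+\bar E$, where $E$ has $ne_i-t_i$ points on $C_i$. (For a conjugate pair of components, take half of the points on one, and the conjugates of the other half.) The line bundle $L=\mathcal O_C(2e-n)(E)$ has degree $2ee_i-t_i\ge ee_i$ on $C_i$. The dualizing sheaf of $C$ is $\mathcal O_C(e-3)$, so
$$H^1(L(-1))^*=H^0(L^{-1}(e-2))=0,$$
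because the last bundle has negative degree on every component. Thus $H^0(L)$ surjects onto the restriction of $L$ to any finite line section of $C$. In particular $L$ has no base points.

Let $s_j$ be a basis of $H^0(L)$, viewed as rational sections of $\mathcal O_C(2e-n)$, and let $\bar s_j$ be their conjugates under the real structure. Then $f\sum s_j\bar s_j$ is a regular real section of $\mathcal O_C(4e)$. It is therefore the restriction of a real form $Q$ of degree $4e$. On $Z(G)$, the form $Q$ is $f$ times a strictly positive factor.

For small $\delta>0$, the set $\{\rho^eG^2\le\delta Q\}$ lies near $K_0$. Near a cut point it is $\{v^2\le\delta u\}$ in suitable local coordinates. Elsewhere it is the standard thin neighbourhood $\{\rho^eG^2/Q\le\delta\}$ of the graph. So it is a thickened tree, that is, a disc. Its boundary $Z(\rho^eG^2-\delta Q)$ is a single oval, which converges to $K_0$ as $\delta\to0$. ∎

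## 4. Cabling nodal curves

We turn to Theorem 1(b).

A *diagram* is the image of a generic immersion of finitely many circles in $\mathbb R^2$, up to isotopy. Write $\Gamma\to\Delta$ if $\Delta$ is obtained by smoothing some of the crossings of $\Gamma$, each in either of the two ways.

A squarefree real form *represents* $\Gamma$ if it has no real zeros at infinity, its real singular points are nodes with real branches, and its real locus is isotopic to $\Gamma$. We call $\Gamma$ *$d$-realizable* if it is represented by a form of degree $d$ that is irreducible over $\mathbb R$. We identify forms of degree $d$ with the space $\mathcal P_d$ of real polynomials of degree at most $d$ in two variables.

We recall a classical fact: **the nodes of a reduced plane curve $C$ of degree $d$ impose independent conditions on forms of degree $d-2$**, and hence on forms of any larger degree. To see this, fix a node $p$ and a line transverse to $C$. On the normalization, take a differential with simple poles of residues $\pm1$ over $p$, and otherwise only simple poles over the line. It exists because the line meets every component. It is a section of $\omega_C(1)=\mathcal O_C(d-2)$ that is nonzero at $p$ and zero at the other nodes.

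Let $F\in\mathcal P_d$ represent a diagram. For $F'$ near $F$ and each real node $p$, let $v_p(F')$ be the value of $F'$ at its critical point near $p$. The differential of $v_p$ at $F$ is evaluation at $p$. Consequently,
$$(v_p)_p\ \text{ is a submersion at }F.\tag{1}$$
By the Morse lemma with parameters, $F'$ is locally $xy+v_p(F')$. So the signs of the $v_p$ determine its real locus.

**Lemma 4 (after Brusotti).** *Let $F\in\mathcal P_d$ represent $\Gamma$, and let $\Gamma\to\Delta$, where $\Delta$ has $\nu$ crossings. Suppose $\nu<a(d-a)$ whenever $F$ has a real factor of degree $a$ with $0<a<d$. Then $\Delta$ is $d$-realizable.*

*Proof.* Require $v_p=0$ at the retained crossings, and prescribe the appropriate signs at the others. By (1), this defines a manifold of codimension $\nu$ with $F$ in its closure. Its members near $F$ have real locus $\Delta$.

The forms having a real factor of degree $a$ form a closed semialgebraic set of codimension $a(d-a)$. Near $F$, only the degrees $a$ in the hypothesis occur. So our manifold contains irreducible forms arbitrarily near $F$. ∎

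A *$q$-cable* of a diagram is obtained as follows. Replace each edge by $q$ parallel strands and each crossing by a $q\times q$ grid. Then insert any number of *half-twists* along the edges. In a half-twist the $q$ strands run as graphs over the edge, and every two cross exactly once. Smoothing all its crossings along the cable removes a half-twist.

**Lemma 5.** *Let $\Gamma$ be $d$-realizable, with $\nu$ crossings. Assign an integer $t_e\ge0$ to each edge $e$, with $\nu+\sum t_e\le d^2/2$. For every $q\ge2$, some product of $q$ irreducible forms of degree $d$ represents a $q$-cable of $\Gamma$ with at least $t_e$ half-twists on each edge $e$.*

*Proof.* Let $F$ be an irreducible representative, and identify $\Gamma$ with $Z(F)$. We choose $t_e$ marked points on each edge $e$ so that the set $T$ of crossings and marked points imposes independent conditions on $\mathcal P_{d-1}$. This can be done one point at a time, starting from the crossings. Indeed, $\dim\mathcal P_{d-1}>d^2/2$, and by irreducibility no nonzero element of $\mathcal P_{d-1}$ vanishes on an arc of $\Gamma$.

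For $p\in T$, let $A_p\in\mathcal P_{d-1}$ equal 1 at $p$ and 0 on the rest of $T$. The subspace of $\mathcal P_d$ vanishing on $T$ contains $1-\sum A_p$. It also contains $\ell A_p$ for every affine function $\ell$ vanishing at $p$. Hence it has no other base point in $\mathbb R^2$, and its members have arbitrary differential at each $p\in T$.

By Sard's theorem, a generic member $H$ has only simple zeros on the open edges. At each crossing its differential is nonzero along both branches. The same base point argument, applied to the crossings alone, gives $G\in\mathcal P_d$ that vanishes at the crossings but at no other zero of $H$ on $\Gamma$.

Parametrize $\Gamma$ by an immersion $\gamma$ with unit normal $\mathbf n$. If $R\in\mathcal P_d$ vanishes at the crossings, (1) gives a smooth path $F_{R,t}=F+tR+O(t^2)$ along which all real nodes persist. Their branches vary smoothly with $t$. So $Z(F_{R,t})$ is parametrized by
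$$\gamma+\bigl(tu_R+O(t^2)\bigr)\mathbf n,\qquad u_R=-\frac{R\circ\gamma}{(\partial_{\mathbf n}F)\circ\gamma},$$
with the error measured in $C^1$. The function $u_R$ extends smoothly over the crossings, where its denominator has simple zeros. The function $u_H$ is nonzero there. Its zeros are simple and include the marked points.

Take $R_i=iH+\eta i^2G$ for $1\le i\le q$, with $\eta>0$ small. Then
$$u_{R_i}-u_{R_j}=(i-j)\bigl(u_H+\eta(i+j)u_G\bigr).$$
For $i\neq j$ this has exactly one zero near each zero of $u_H$. These zeros are simple, and there are no others. No three of the $u_{R_i}$ agree at a point, because $u_G\ne0$ near the zeros of $u_H$.

So for small $t\neq0$, the product $\prod_iF_{R_i,t}$ represents a cable with one half-twist at each zero of $u_H$. Its factors are irreducible, since irreducibility is an open condition. ∎

## 5. Diagrams of words

Encode an arrangement by a balanced word of parentheses, writing $\mathsf U$ for an opening and $\mathsf D$ for a closing parenthesis. Ovals are matched pairs, and $|W|$ is the number of ovals of the word $W$. A subword $\mathsf{UD}$ is a *peak* (an empty oval), and $\mathsf{DU}$ is a *valley*.

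A *gap* is a position between consecutive letters or at an end. Its *level* is the number of ovals enclosing it. The *level* of an oval is the number of ovals enclosing it, itself included. The word $W^{[q]}$ is obtained by repeating every letter $q$ times.

Define a diagram $\Gamma(W,s)$ in an annulus $(\mathbb R/\mathbb Z)\times\mathbb R$, embedded in the plane. Draw $s$ horizontal circles, the *rows*. Place the letters of $W$ in order at points of $(0,1)$. For each matched pair, draw a rectangle whose vertical sides, the *columns*, are at these two points and cross all rows. Make enclosing rectangles taller, so that the rectangles are disjoint, and make the picture symmetric between top and bottom.

Thus $\Gamma(W,s)$ has $2s|W|$ crossings, and $\Gamma(W,0)$ is the arrangement $W$. The $q$-cable of $\Gamma(W,3)$ without half-twists is $\Gamma(W^{[q]},3q)$.

At a crossing of a column with the top row, smoothing **L** joins the upper part of the column to the row on the left, and the lower part to the row on the right. Smoothing **R** is the other one. Whenever we use L or R on the top row, we use its mirror image on the bottom row.

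A *break* in a gap is the following modification. Remove a short piece from both the top and the bottom row. Join the two left ends by a new column, and the two right ends by another. Both new columns cross the other $s-2$ rows.

**Lemma 6.** *Let $W$ be nonempty.*

**(Flip)** *Let $s\ge2$, and let $V$ be obtained by replacing any set of valleys of $W$, possibly empty, by peaks. Then $\Gamma(W,s)\to\Gamma(V,s-2)$, by smoothing only the top and bottom rows. The $i$-th letter of $V$ occupies column $i-1$, with indices read cyclically.*

**(Insert)** *Let $s\ge3$, and make $b_g$ breaks in each interior gap $g$ of $\Gamma(W,s)$. The result smooths to $\Gamma(V,s-2)$, where $V$ is obtained by inserting $(\mathsf{UD})^{b_g}$ in each gap $g$.*

**(Erase)** *Let $s\ge1$, and let $V$ be obtained by deleting a peak of $W$. Then $\Gamma(W,s)\to\Gamma(V,s)$.*

*Proof.* (Flip) Use R at the first letter of each chosen valley, and L elsewhere. For a chosen valley at positions $i,i+1$, the upper parts of columns $i$ and $i+1$ become joined, and so do the lower parts of columns $i-1$ and $i$. For every other position $j$, the upper part of column $j$ is joined to the lower part of column $j-1$.

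Label the lower part of column $j-1$ by $j$. The effect at a chosen valley is to replace matched pairs $(a,i)$, $(i+1,b)$ by $(a,b)$, $(i,i+1)$. This is the matching of $V$. No closed component appears in the upper half, because each new junction connects the right end of one arc to the left end of an arc further right.

This description also holds in the universal cover of the annulus, so it determines the disjoint upper arcs up to isotopy. The lower half is the mirror image.

(Insert) If there are no breaks, use (Flip) with no valleys. Otherwise use L everywhere. A piece of the top row between consecutive breaks starts at a new column $c_0$, crosses old columns $c_1,\dots,c_t$ (possibly $t=0$), and ends at a new column $c_{t+1}$. After smoothing, the old letters occupy $c_0,\dots,c_{t-1}$, while $c_t$ and $c_{t+1}$ form an empty oval. So each break contributes one peak in its gap.

(Erase) The top of the empty rectangle and the top row bound a two-sided face. Smoothing both corners along the row has the same effect as pushing the top of the rectangle below that row. Repeat until the rectangle crosses only the bottom row. Of the last two crossings, smooth one along the row and the other across it. This absorbs the rectangle into the row. ∎

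We call one application of (Flip) a *round*.

## 6. The construction

### Coarsening a word

The *core* of $W$ is the word formed by its ovals of height at least 3. Let $c$ be their number. The word $W$ is obtained from its core by inserting, in each of the $2c+1$ gaps $g$, a balanced word $B_g$ whose ovals have height at most 2. The word $B_g$ may be empty.

For $q\in\{8,9\}$, define a word $W'$ in two steps.

1. For a gap $g$ of the core, let $j\in\{0,\dots,q-1\}$ be its level modulo $q$, and put $Z_g=\mathsf U^{q-j}\mathsf D^{q-j}$. Insert $Z_gZ_g$ in each gap $g$ of the core, and call the result $X$. Every empty oval of $X$ has level divisible by $q$.
2. In the middle of each valley of $X$ insert $\mathsf D^j\mathsf U^j$, where $j\in\{0,\dots,q-1\}$ is the level of that gap modulo $q$.

Now all peaks and valleys are at levels divisible by $q$. So the resulting word equals $W'^{[q]}$ for a unique balanced word $W'$.

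Step 2 splits only ovals whose levels are not divisible by $q$. Thus the ovals of $W'$ correspond, with their nesting, to the ovals of $X$ of level divisible by $q$. Each of these is either a core oval or the empty oval of a copy of some $Z_g$. We conclude:

**(C)** *We have $|W'|\le5c+2$. Every nonempty oval of $W'$ is a core oval of $W$, with its level divided by $q$. If $c=0$, then $W'=\mathsf{UDUD}$.*

**Proposition 7.** *Let $W$ be nonempty. If $\Gamma(W',3)$ is $d$-realizable and $6|W'|+2|W|\le d^2/2$, then $\Gamma(W,q-6)$ is $qd$-realizable.*

*Proof.* We first transform the word $W'^{[q]}$ into $W$, and then carry out the transformation on a cable.

**The words.** Assign to each valley of $X$ a word $B$. It is $B_g$ for the valley between the two copies of $Z_g$, and empty for all other valleys. We operate simultaneously on the disjoint subwords $\mathsf D^j\mathsf U^j$ inserted in Step 2. Write $j=2i+\varepsilon$ with $\varepsilon\in\{0,1\}$.

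Since $\mathsf D(\mathsf{UD})^b\mathsf U=(\mathsf{DU})^{b+1}$, one round can perform
$$\mathsf D^a(\mathsf{UD})^b\mathsf U^a\longmapsto\mathsf D^{a-1}(\mathsf{UD})^{b+1}\mathsf U^{a-1}.\tag{2}$$

(i) Perform $q$ rounds. Apply (2) in $2i$ of them, and leave this subword unchanged in the others. It becomes $\mathsf D^\varepsilon(\mathsf{UD})^{2i}\mathsf U^\varepsilon$.

(ii) Insert $|B|$ peaks at its midpoint. Because $2i$ is even, the result is $\mathsf D^\varepsilon(\mathsf{UD})^{2i+|B|}\mathsf U^\varepsilon$.

(iii) Perform one round, applying (2) if $\varepsilon=1$. This gives $(\mathsf{UD})^{j+|B|}$.

(iv) Perform one round to obtain $(\mathsf{UD})^jB$. This is possible because $B$ is a concatenation of words $\mathsf U(\mathsf{UD})^b\mathsf D$ with $b\ge0$, and each arises from $(\mathsf{UD})^{b+1}$ by flipping its $b$ valleys.

(v) Erase the words $(\mathsf{UD})^j$ and all copies of the $Z_g$, one peak at a time. What remains is $W$.

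**The diagrams.** Start from the $q$-cable of $\Gamma(W',3)$, which has $3q$ rows. Stage (i) uses up the cables of the top and bottom rows. It does not touch the cable of the middle row.

It also shifts every letter by exactly $q$ columns. Each midpoint in stage (ii) is preceded by a multiple of $q$ letters, since it was the middle of a valley of $W'^{[q]}$. After the shift it therefore still lies between two bundles of $q$ columns. In other words, it lies over an edge of the middle row of $\Gamma(W',3)$. Prescribe $2|B|$ half-twists on that edge. At most $2|W|$ half-twists are prescribed in total, so Lemma 5 applies. Remove all surplus half-twists by smoothing.

Two consecutive half-twists can be smoothed to a break of the $q$ middle rows. To see this, let $\sigma_a$ denote a crossing of the strands in positions $a$ and $a+1$ from the top. Following the top strand through the first half-twist, we find the subsequence $\sigma_1\cdots\sigma_{q-1}$. Following the bottom strand through the second, we find the subsequence $\sigma_{q-2}\cdots\sigma_1$. Smooth all other crossings along the cable, leaving
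$$\sigma_1\cdots\sigma_{q-2}\,\sigma_{q-1}\,\sigma_{q-2}\cdots\sigma_1,$$
and smooth $\sigma_{q-1}$ across the cable. The top strand now descends across $q-2$ strands and joins the bottom strand, and the mirror image of this follows. This is a break.

So we have the breaks needed in stage (ii), and Lemma 6 carries out all five stages. They leave $3q-2q-2-2-2=q-6$ rows. Hence the cable smooths to $\Gamma(W,q-6)$.

This diagram has at most $6|W|\le3d^2/2<(q-1)d^2$ crossings. Every real factor of the form representing the cable has degree divisible by $d$. So Lemma 4 applies. ∎

For $q=9$ the proposition reproduces three rows, so it can be iterated. For $q=8$ it leaves two rows, which one further round removes.

### Proof of Theorem 1(b)

Let $W_0$ encode $S$, and write $\omega=\omega(S)$. Put $W_{k+1}=W_k'$, using $q=8$ for $k=0$ and $q=9$ afterwards. Let $a_0=1$ and $a_k=8\cdot9^{k-1}$ for $k\ge1$. Let $c_k$ be the number of core ovals of $W_k$.

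**Sizes.** Since $n_h\le\omega^2/h^2$, we have $|W_0|\le2\omega^2$, and all heights in $W_0$ are at most $\omega$. We claim that
$$c_k\le4\omega^2/a_k^2.\tag{3}$$

This is clear for $k=0$. Let $k\ge1$ and $a=a_k$, an even number. By (C), the nonempty ovals of $W_k$ are ovals of $W_0$, with levels divided by $a$. A core oval of $W_k$ surrounds another nonempty oval. So, as an oval of $W_0$, it has level divisible by $a$ and height greater than $a$.

Starting from each such oval, form a chain of $a/2$ ovals of $W_0$ by repeatedly passing to a child of greatest height. The divisibility of the starting levels makes these chains disjoint. All their ovals have height greater than $a/2$. Therefore
$$c_k\cdot\frac a2\le\sum_{h>a/2}\frac{\omega^2}{h^2}\le\frac{2\omega^2}{a},$$
which proves (3).

Let $K\ge1$ be least with $a_{K-1}\ge\omega$. Then $a_K\le81\omega$. The bound on heights gives $c_{K-1}=0$, so $W_K=\mathsf{UDUD}$.

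**Degrees.** Let $m_0$ be the least multiple of $2a_K$ with $m_0\ge900\omega$. Then $m_0\le1062\omega$. Put $d_k=m_0/a_k$ for $0\le k\le K$. These are even integers, and $d_K>10$.

The diagram $\Gamma(W_K,3)$ is a union of five round circles with 12 crossings. Multiply their equations by $(d_K-10)/2$ distinct conics without real points. All real factors of this product have even degree, and $12<2(d_K-2)$. By Lemma 4, $\Gamma(W_K,3)$ is $d_K$-realizable.

For $0\le k<K$, put $x=\omega/a_{k+1}\ge1/81$. By (C) and (3),
$$|W_{k+1}|\le20\cdot81\,x^2+2,\qquad |W_k|\le20\cdot81^2x^2+2.$$
For $k=0$, the second inequality follows instead from $|W_0|\le2\omega^2$. Hence
$$6|W_{k+1}|+2|W_k|\le272160\,x^2+16\le377136\,x^2<\frac{(900x)^2}{2}\le\frac{d_{k+1}^2}{2}.$$

Apply Proposition 7 for $k=K-1,\dots,0$. It shows that $\Gamma(W_0,2)$ is $m_0$-realizable. A round with no valleys flipped gives $\Gamma(W_0,2)\to\Gamma(W_0,0)=S$. By Lemma 4, $S$ is the real locus of a form of degree $m_0$ with no real singular points and no real zeros at infinity.

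Finally, let $m\ge m_0$. Multiply this form by conics without real points and, if $m$ is odd, by the line at infinity, so as to reach degree $m$. The product has no real singular points. A small generic perturbation is nonsingular and realizes $S$. ∎
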